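\documentclass[aps,prb,preprint]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\ec}{e_{\rm c}}
\newcommand{\eps}{\varepsilon}
\begin{document}

\title{Exchange and Correlation of Many Interacting Electrons in a Harmonic Confinement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the ground-state energy of $N$ two-dimensional electrons in a parabolic potential, at any fixed Coulomb coupling $\gamma>0$, with an error $o(N)$. The expansion has five terms, all in closed form. It is proved by matching upper and lower bounds and holds for open and closed shells alike. In particular, the correlation energy per electron tends to $-0.192496\ldots\gamma^2$. The result is compared with earlier numerical, formal and rigorous work.
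\end{abstract}
\maketitle

\section{Introduction}

In this paper the ground-state energy of a large parabolic quantum dot is derived rigorously, down to and including the correlation energy. A quantum dot holds an adjustable number of electrons in a thin semiconductor layer. Its lateral potential is often close to harmonic, and it can be filled with anything from one electron to many hundreds \cite{RM}.

We consider the standard model of $N$ electrons with spin $1/2$ in the plane. In oscillator units,
\begin{equation}
H=\sum_{i=1}^N\frac{p_i^2+r_i^2}{2}+\gamma\sum_{i<j}\frac1{|r_i-r_j|}. \label{H}
\end{equation}
Let $E(N,\gamma)$ be its ground-state energy, and let $E_{\rm HF}(N,\gamma)$ be the infimum over Slater determinants. For even $N$ the ground level contains a state with equally many up and down spins.

Luczak, Brosens, Devreese and Lemmens \cite{LBDL} estimated $E$ for the closed shells $N=6,12,20$ with a many-body diffusion algorithm. Pad\'e approximants \cite{GPP}, coupled-cluster theory and fixed-node Monte Carlo \cite{PL} have also been applied, without proven error bounds. For large $N$, Lieb, Solovej and Yngvason \cite{LSY} proved that Thomas--Fermi theory gives the leading order, and that at fixed confinement it reduces to classical electrostatics. Corrections within Thomas--Fermi theory were studied in \cite{OHK}. Kunz and Rueedi \cite{KR} obtained exchange and correlation terms by a formal expansion, and scaling laws for the correlation energy were investigated numerically in \cite{Odr}.

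Correlation energies have been established rigorously for homogeneous gases in the mean-field scaling \cite{MF,CL}, and very recently for three-dimensional jellium \cite{CMZ}. I know of no proof for a confined Coulomb system.

With the classical radius $R=(3\pi\gamma N/4)^{1/3}$, we shall prove
\begin{equation}
E(N,\gamma)=\frac35NR^2+\frac{9N^2}{16R^2}-\frac{8\sqrt3}{7\pi}\frac{\gamma N^{3/2}}{R}
-\frac{\pi^2+3}{12\pi^2}\frac N{\gamma^2}+\ec\gamma^2N+o(\gamma^2N). \label{main}
\end{equation}
Here $\ec$ is the second-order energy per electron of the planar electron gas,
\begin{equation}
\ec=-\frac1{(2\pi)^3}\int\frac{dq\,dh\,dh'}{q^2+q\cdot(h-h')}
\left[\frac2{q^2}-\frac1{|q|\,|q+h-h'|}\right], \label{ec}
\end{equation}
integrated over $|h|,|h'|<1<|h+q|,|h'-q|$. Both parts of the integral converge absolutely, and its value is known \cite{RK,LG}:
\[
\ec=\ln2-1+\beta(2)-\frac{8}{\pi^2}\beta(4)=-0.192496\ldots,
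\]
where $\beta$ is the Dirichlet beta function.

Section II develops the method and proves the two bounds. Section III states the resulting theorem and compares it with other work, and Section IV concludes.

\section{The local Fermi-sea method}

The dot is compared, near each point, with a uniform gas of the local density. Several tools are borrowed:
\begin{itemize}
\item the sliding localization of Conlon, Lieb and Yau \cite{CLY};
\item the localization and merging of states in Fock space \cite{Lew,LLS};
\item the completion of squares with cubic operators \cite{Has,GHNS}, which is also central in \cite{CMZ};
\item Lieb's variational principle \cite{Lieb}.
\end{itemize}
A direct reduction to boxes would create a surface energy comparable to or larger than the term we seek. We avoid it by blending each piece of the dot smoothly into a free Fermi sea.

\subsection{Units and electrostatics}

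Fix $\gamma_0,\tau>0$ and let $N\to\infty$ with $\gamma_0\le\gamma\le N^{1/8-\tau}$. Put
\[
\Lambda=\sqrt{3N},\qquad k_0=\Lambda/R,\qquad g=\gamma/k_0 .
\]
In the variables $x=k_0r$, the operator $H/k_0^2$ becomes
\[
H'=\sum_i\Big(\frac{p_i^2}2+V_{\rm c}(x_i)\Big)+g\sum_{i<j}\frac1{|x_i-x_j|},
\qquad V_{\rm c}(x)=\frac{\pi g|x|^2}{8\Lambda}.
\]
Since $g\propto\gamma^{4/3}N^{-1/6}$ and $\gamma^4=4g^3\Lambda/\pi$, we have
\begin{equation}
g\to0,\qquad c\,g^{-3}\le\Lambda\le g^{-C}. \label{range}
\end{equation}
A quantity is called \emph{negligible} if it is $o(g^2\Lambda^2)$, which corresponds to the error in (\ref{main}). Note that $\Lambda/g=O(g^2\Lambda^2)$.

We write $\hat f(q)=\int e^{-iqx}f(x)dx$, $\|f\|_{(s)}^2=(2\pi)^{-2}\int|q|^{2s}|\hat f|^2$ and $\cD_v(f)=\frac12\int f\,(v*f)$. The Coulomb energy is $\cD(f)=\cD_{1/r}(f)=\pi\|f\|_{(-1/2)}^2$.

The classical density and its local Fermi momentum are
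\[
\bar\rho(x)=\frac{\rho_0(x/\Lambda)}{2\pi},\qquad \rho_0(x)=(1-|x|^2)_+^{1/2},\qquad k(x)=\sqrt{2\pi\bar\rho(x)} .
\]
We have $\int\bar\rho=N$ and $\|\nabla\bar\rho\|_1\le C\Lambda$. Since $\hat\rho_0=O(|q|^{-2})$, also $\|\bar\rho\|^2_{(3/4)}\le C\Lambda^{1/2}$. The potential of a flattened ellipsoid is
\[
(\rho_0*r^{-1})(x)=\frac\pi2\int_{(|x|^2-1)_+}^\infty\Big(1-\frac{|x|^2}{1+s}\Big)\frac{ds}{(1+s)\sqrt s}.
\]
It follows that $V_{\rm c}+g\bar\rho*r^{-1}=\pi g\Lambda/4+\zeta$ with $\zeta(x)=g\Lambda\,\zeta_0(x/\Lambda)$. The function $\zeta_0$ vanishes on the closed unit disc and is positive outside it. It is locally Lipschitz and grows quadratically. Every density $n$ of mass $N$ therefore satisfies
\begin{equation}
\int V_{\rm c}n+g\cD(n)=\frac{3\pi g\Lambda N}{20}+\int\zeta n+g\cD(n-\bar\rho). \label{class}
\end{equation}
Adding the kinetic and exchange energies of $\bar\rho$, we define
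\begin{equation}
E_0=\frac{3\pi g\Lambda N}{20}+\frac\pi2\int\bar\rho^2-g\int\frac{4k}{3\pi}\bar\rho
=\frac{3\pi g\Lambda N}{20}+\frac{\Lambda^2}{16}-\frac{8g\Lambda^2}{21\pi}. \label{E0}
\end{equation}

The Fermi pressure deforms $\bar\rho$ slightly. The next lemma computes the resulting gain.

\medskip\noindent\textbf{Lemma 1.} \emph{Let $\sigma$ range over smooth functions with zero integral and compact support in the open unit disc. Let $U$ range over functions in $C_c^\infty(\mathbb R^2)$ that are constant near the closed unit disc. Then}
\[
-\inf_\sigma\Big[\cD(\sigma)+\frac12\int\rho_0\sigma\Big]
=\inf_U\frac1{4\pi}\Big\|\frac{\rho_0}2+U\Big\|_{(1/2)}^2=c_*:=\frac{\pi^2+3}{144\pi}.
\]

\noindent\emph{Proof.} The annihilator of the functions $U$ in $\dot H^{-1/2}$ consists of the neutral distributions supported in the closed disc. The functions $\sigma$ are dense in it, by dilation and mollification. The first equality is thus Hilbert space duality.

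By convexity we may take $\sigma$ radial. Put $t=\rho_0(x)$ and let $P_{2j}$ be the Legendre polynomials. On the disc, the charge $P_{2j}(t)/t$ has the Coulomb potential $\pi^2P_{2j}(0)^2P_{2j}(t)$ \cite{Wolfe}. Expand $\sigma=\sum_{j\ge1}s_jP_{2j}(t)/t$; neutrality excludes $j=0$. Using $dx=2\pi t\,dt$ and $\int_0^1tP_{2j}\,dt=-P_{2j}(0)/[(2j-1)(2j+2)]$, the functional becomes
\[
\sum_{j\ge1}\Big[\frac{\pi^3P_{2j}(0)^2}{4j+1}s_j^2-\frac{\pi P_{2j}(0)}{(2j-1)(2j+2)}s_j\Big].
\]
Its infimum is
\[
-\frac1{4\pi}\sum_{j\ge1}\frac{4j+1}{(2j-1)^2(2j+2)^2}
=-\frac1{12\pi}\sum_{j\ge1}\Big[\frac1{(2j-1)^2}-\frac1{(2j+2)^2}\Big]=-c_* .\qquad\square
\]

\subsection{The uniform gas}

Consider the Fock space over a torus of side $L$. Let $P$ project on $|p|\le1$. Decompose the electron field into particles and holes, $\psi=a+b^*$, with $a=(1-P)\psi$ and $b^*=P\psi$. Let $c_\alpha$ annihilate the particle or hole $\alpha=(p,\text{spin})$, and put
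\[
\xi_\alpha=\tfrac12|p^2-1|,\qquad K=\sum_\alpha\xi_\alpha c_\alpha^*c_\alpha,\qquad \cN=\sum_\alpha c_\alpha^*c_\alpha .
\]

For a real even potential $v$, periodized on the torus, let $\cV[v]$ be the pair interaction, Wick ordered with respect to the Fermi sea. Suppose a state has one-body density matrix $\Gamma$, density $n$ and pair density $n_2$. Its \emph{cumulant} is
\[
\lambda(x,y)=n_2(x,y)-n(x)n(y)+|\Gamma(x,y)|^2,
\]
where $|\cdot|^2$ includes the spin sums. With $\delta\Gamma=\Gamma-P$ and its density $\delta n$,
\begin{equation}
\langle\cV[v]\rangle=\frac12\iint v(x-y)\big\{\lambda(x,y)+\delta n(x)\delta n(y)-|\delta\Gamma(x,y)|^2\big\}. \label{Vexp}
\end{equation}
From $\Gamma^2\le\Gamma$ we obtain
\begin{equation}
\delta\Gamma^2\le(1-P)\Gamma(1-P)+P(1-\Gamma)P,\qquad \|\delta\Gamma\|^2_{\rm HS}\le\langle\cN\rangle. \label{HS}
\end{equation}
Finally, let $Y_m=e^{-mr}/r$, so that $\hat Y_m=2\pi(q^2+m^2)^{-1/2}$.

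\medskip\noindent\textbf{Proposition 2.} \emph{For each $\eps>0$ there is $g_0>0$ with the following property. If $0<m\le g<g_0$ and $L$ is large enough, depending on $g$, $m$ and $\eps$, then}
\begin{equation}
(1-\eps)K+g\cV[Y_m]\ge-\Big(\frac{|\ec|}{2\pi}+\eps\Big)g^2L^2 . \label{unif}
\end{equation}
\emph{For states with $\lambda=0$, the expectation obeys the same bound with $\ec$ replaced by $0$.}

\medskip\noindent\emph{Proof.} Fix a normalized vector $\Psi$. Put $\cK=\langle K\rangle+g^2L^2$ and $\cL=\ln(1/g)$. Throughout, $L$ is so large that lattice sums are close to their integrals, and $o(1)$ refers to $g\to0$.

The Wick-ordered density is $D(x)+B(x)+B^*(x)$, where $D=a^*a-b^*b$ and $B=ba$, summed over spin. With the pair operator $\Pi[v]=\frac12\iint v(x-y)B(x)B(y)$,
\begin{multline}
\cV[v]=\Pi[v]+\Pi[v]^*+\frac12\iint v(x-y)\big\{{:}D(x)D(y){:}+2B^*(x)B(y)\\
+2D(x)B(y)+2B^*(y)D(x)\big\}. \label{split}
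\end{multline}

\emph{Step 1: energy shells.} Put $\delta_j=2^jg$. Shell $0$ consists of the modes with $\xi\le g$, and shell $j\ge1$ of those with $\delta_j/2<\xi\le\delta_j$. The expected number of excitations in shell $j$ is at most $C\cK/\delta_j$. In particular $g\langle\cN\rangle\le C\cK$.

A field restricted to the shells up to $j$ has norm at most $C\delta_j^{1/2}$. Moreover $\|b(x)\|\le C$, and holes have $\xi\le1/2$. Let a superscript $(j)$ denote the part of a product $ba$ in which the larger of the two shell indices is $j$. Let the factor in shell $j$ act on $\Psi$, and bound the other one in norm. For every $y$ this gives
\begin{equation}
\int\big\|\big(b(x+y)a(x)\big)^{(j)}\Psi\big\|^2dx\le C\min(1,\delta_j^{-1})\,\cK . \label{shell}
\end{equation}
Summing the square roots over $j$,
\begin{equation}
\int\|b(x+y)a(x)\Psi\|^2dx\le C\cL^2\cK . \label{allshell}
\end{equation}

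\emph{Step 2: a bound on pair operators.} For $S\ge0$, let $\Pi_S[v]$ be $\Pi[v]$ with every $c_\alpha$ replaced by $e^{-S\xi_\alpha}c_\alpha$. Let $B_q$ denote the Fourier components of $B(x)$, with the same factors. They commute, so
\[
\Pi_S[v]=\frac1{2L^2}\sum_q\hat v(q)\sum_j\big(B_{-q}^{(\le j)}+B_{-q}^{(<j)}\big)B_q^{(j)} .
\]
The two energies of a pair with momentum transfer $q$ add up to at most $|q|+q^2/2$. Hence $B_q^{(j)}$ vanishes unless $q\in A_j$, where $A_0=\{|q|\le3\}$ and
\[
A_j=\{c\min(\delta_j,\delta_j^{1/2})\le|q|\le C\max(1,\delta_j^{1/2})\},\qquad j\ge1 .
\]
The commutator $[B_q^{(\le j)},B_q^{(\le j)*}]$ is at most the number of pairs involved. Therefore
\[
\|B_q^{(\le j)*}\Psi\|\le\|B_q^{(\le j)}\Psi\|+CL\min(\delta_j,1)^{1/2},
\]
and likewise for $B_q^{(<j)}$.

Now apply the Cauchy--Schwarz inequality in $q$, Parseval's identity, (\ref{shell}), and $gL\le\cK^{1/2}$. With $\|\hat v\|_{A}^2=L^{-2}\sum_{q\in A}\hat v(q)^2$, the result is
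\begin{gather}
g|\langle\Pi_S[v]\rangle|\le C\big(\Theta_S[v]+g\cL^2\sup|\hat v|\big)\cK, \label{pair}\\
\Theta_S[v]=g^{1/2}\|\hat v\|_{A_0}+\sum_{j\ge1}\min(\delta_j,\delta_j^{-1})^{1/2}e^{-S\delta_j/2}\|\hat v\|_{A_j}.\nonumber
\end{gather}

\emph{Step 3: only pair operators matter.} Let $\kappa_0=g^{2/3}$, $\kappa_1=g^{1/4}$ and $\kappa_2=g^{-2}$. Split $Y_m$ into
\[
v_0=Y_m-Y_{\kappa_0},\quad v_1=Y_{\kappa_0}-Y_{\kappa_1},\quad v_2=Y_{\kappa_1}-Y_{\kappa_2},\quad v_3=Y_{\kappa_2}.
\]
Each piece is nonnegative and has a nonnegative Fourier transform. We claim that
\begin{equation}
g\langle\cV[Y_m]\rangle\ge2g\operatorname{Re}\langle\Pi[v_1+v_2]\rangle-o(1)\cK . \label{onlypair}
\end{equation}

(a) The operator $\cV[v_0]$ differs by contractions from the nonnegative operator $\cD_{v_0}(D+B+B^*)$. The single contraction is diagonal in momentum and bounded by $Cv_0(0)\cN\le C\kappa_0\cN$. The double contraction is at most
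\[
CL^2\int\hat v_0(q)\min(|q|,1)\,dq\le C\kappa_0^2\cL L^2 .
\]
Thus $g\langle\cV[v_0]\rangle\ge-Cg^{1/3}\cL\,\cK$.

(b) The operator $\cV[v_3]$ differs from the ordinary, nonnegative pair interaction by at most $C\hat v_3(0)(\cN+L^2)$. Thus $g\langle\cV[v_3]\rangle\ge-Cg\cK$.

(c) For $v_1$ we use $\iint v_1\,(D+2B)^*(x)\,(D+2B)(y)\ge0$. Normal ordering of $D(x)D(y)$ in this integral costs at most $v_1(0)\cN$. By (\ref{allshell}), the integral in (\ref{split}) therefore has expectation at least
\[
-\iint v_1\langle B^*(x)B(y)\rangle-C\kappa_1\langle\cN\rangle\ge-C\kappa_0^{-1}\cL^2\cK-C\kappa_1\langle\cN\rangle .
\]
Multiplied by $g$, this is $-o(1)\cK$.

(d) For $v_2$, the $B^*B$ term is nonnegative. So are the particle--particle and hole--hole parts of ${:}DD{:}$. The particle--hole part is at least $-C\kappa_1^{-1}\cL^2\cK$, by (\ref{allshell}) and $\|v_2\|_1\le2\pi/\kappa_1$.

It remains to bound $\int\langle D(x)\tilde B(x)\rangle dx$, where $\tilde B=v_2*B$. First, $\|\tilde B(x)\|\le C/\kappa_1$. To see this, write $b=s*b$ with a Schwartz function $s$. Then $\tilde B(x)$ is an integral over $u$ of $b(u)$ times the field $a$ smeared with $s(\cdot-u)v_2(x-\cdot)$. Its norm is at most a constant times the sum, over unit squares, of the $L^2$ norms of $v_2$. That sum is $O(\cL^{1/2}+\kappa_1^{-1})$.

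Now let $c$ be $a$ or $b$. The field $b$ and the part of $a$ with $|p|\le2$ are bounded, and we apply (\ref{allshell}) to $\tilde B\Psi$. The part of $a$ with $|p|>2$ commutes with $\tilde B$ and is controlled by $K$. Hence
\[
\int\|c(x)\tilde B(x)\Psi\|^2dx\le C\kappa_1^{-2}\cL^2\cK .
\]
It follows that
\[
g\Big|\int\langle D\tilde B\rangle\,dx\Big|\le Cg\langle\cN\rangle^{1/2}\kappa_1^{-1}\cL\,\cK^{1/2}\le Cg^{1/4}\cL\,\cK .
\]
This proves (\ref{onlypair}).

Next, let $\hat w=2\pi\varphi(q)/|q|$. Here $\varphi$ is smooth and radial, $0\le\varphi\le1$, and its support is compact and avoids the origin. The Fourier transform of $v_1+v_2-w$ is bounded by $2\pi/|q|$ and, for small $g$, by $C/\kappa_0$. It tends to zero uniformly where $\varphi=1$.

For this potential, the first term of $\Theta_0$ is $O(g^{1/2}\cL^{1/2})$. The $j$th term is at most $C\min(\delta_j,\delta_j^{-1})^{1/2}(1+|\ln\delta_j|)^{1/2}$, and it tends to zero when $A_j$ lies in $\{\varphi=1\}$. So $\Theta_0[v_1+v_2-w]\le\eps$ for small $g$, once $\varphi=1$ on a large enough annulus. Having fixed $\varphi$, choose $S$ so large that $\Theta_S[w]\le\eps$ for small $g$. Then (\ref{pair}) and (\ref{onlypair}) give, with an absolute constant $C$,
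\begin{equation}
g\langle\cV[Y_m]\rangle\ge2g\operatorname{Re}\langle\Pi[w]-\Pi_S[w]\rangle-C\eps\cK . \label{reduced}
\end{equation}

\emph{Step 4: completing the square.} Write $\Pi[w]=\sum_Iw_Ic_I$, where $I$ runs over sets of four modes, and let $\xi_I=\sum_{\alpha\in I}\xi_\alpha$. Define
\[
Z=\int_0^S\Pi_s[w]\,ds=\sum_Iz_Ic_I,\qquad z_I=w_I\frac{1-e^{-S\xi_I}}{\xi_I}.
\]
Let $Z_\alpha$ and $Z_{\alpha\beta}$ be its first and second left derivatives with respect to the anticommuting variables $c$. Then $\sum_\alpha\xi_\alpha c_\alpha Z_\alpha=\Pi[w]-\Pi_S[w]$. For $0<\theta\le1$, expand the nonnegative operator $\sum_\alpha\xi_\alpha X_\alpha^*X_\alpha$ with $X_\alpha=\theta^{1/2}c_\alpha-g\theta^{-1/2}Z_\alpha^*$. This gives
\begin{equation}
\theta K+g\big(\Pi[w]-\Pi_S[w]+\text{h.c.}\big)\ge-\theta^{-1}g^2\sum_\alpha\xi_\alpha Z_\alpha Z_\alpha^* . \label{square}
\end{equation}
In the normal ordering of $Z_\alpha Z_\alpha^*$, the terms with zero and with two contractions are nonpositive. Dropping them,
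\begin{equation}
\sum_\alpha\xi_\alpha Z_\alpha Z_\alpha^*\le\sum_I\xi_I|z_I|^2+\sum_{\alpha,\beta}\xi_\alpha Z_{\alpha\beta}^*Z_{\alpha\beta}. \label{order}
\end{equation}

Since $\hat w$ has compact support, only $O(L^2)$ modes occur in $Z$. Their energies are bounded, and so are the fields restricted to them. Since $w$ is integrable, $Z_{\alpha\beta}$ is a superposition, with total weight at most $C_{\varphi,S}$, of operators
\[
L^{-2}\int e^{i(\pm p_\alpha\pm p_\beta)x}c(x+y)c'(x+y')\,dx
\]
times factors of modulus at most one. Here $c$ and $c'$ are bounded annihilation fields. Apply Parseval's identity in $p_\beta$ and then sum over $\alpha$. The last term of (\ref{order}) is then seen to have expectation at most $C_{\varphi,S}\langle\cN\rangle$. Its contribution to (\ref{square}) is $O(g)\cK$.

For the constant term, $\xi_I|z_I|^2\le|w_I|^2/\xi_I$. Performing the spin sums,
\begin{equation}
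\limsup_{L\to\infty}\frac1{L^2}\sum_I\xi_I|z_I|^2\le\frac1{(2\pi)^6}\int\frac{2\hat w(q)^2-\hat w(q)\hat w(q+h-h')}{q^2+q\cdot(h-h')}\,dq\,dh\,dh' \label{second}
\end{equation}
over the domain of (\ref{ec}). As $\varphi\uparrow1$, the right side tends to $|\ec|/2\pi$ by dominated convergence. Combine (\ref{reduced})--(\ref{second}) with $\theta=1-C'\eps$ and rename $\eps$. This proves (\ref{unif}).

\emph{Step 5: states with $\lambda=0$.} By (\ref{Vexp}) it suffices to show that $g\iint Y_m|\delta\Gamma|^2=o(1)\cK$; compare \cite{GHL}. Let $r_0=g^{-1/4}$. By (\ref{HS}), the region $|x-y|>r_0$ contributes at most $C\cK/r_0$.

In the region $|x-y|<r_0$, split $\delta\Gamma$ in the variable $x$ according to whether $\xi\le g^{1/2}$. Functions in the first range satisfy $\|f\|_\infty^2\le Cg^{1/2}\|f\|_2^2$, so this part contributes at most $Cr_0g^{1/2}\cK$. In the second range, use $1/r\le C(1+p^2)\le Cg^{-1/2}\xi$ and (\ref{HS}). This part contributes at most $Cg^{1/2}\cK$. $\square$

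\subsection{The lower bound for the dot}

\noindent\textbf{Proposition 3.} \emph{Uniformly over all $N$-electron states,}
\[
\langle H'\rangle\ge E_0-c_*\Lambda/g+\ec g^2N-o(g^2\Lambda^2).
\]
\emph{For Slater determinants the term $\ec g^2N$ may be omitted.}

\medskip\noindent\emph{Proof.} Take a state of finite energy, with $\Gamma$, $n$, $n_2$ and $\lambda$ defined as above. Put
\[
m=g^{21/20},\qquad \ell=g^{-11/10},\qquad Y=Y_m .
\]

\emph{Step 1: sliding.} Fix a small $\eta>0$. Let $\chi(x)=\chi_1(x/\ell)$, where $\chi_1$ is even and smooth, with compact support in the open unit square centred at the origin. We require that $0\le\chi_1\le1$, that $\chi_1=1$ on the concentric square of side $1-\eta$, and that $(1-\chi_1^2)^{1/2}$ is smooth. Constants $C$ may now depend on $\eta$. Define
\[
c_2=\int\chi^2,\quad c_4=\int\chi^4,\quad f_2=\frac{\chi^2}{c_2},\quad f_4=\frac{\chi^4}{c_4},\quad G=\frac{\chi^2*\chi^2}{c_4},\quad W=\frac1r-YG .
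\]
Both $c_2$ and $c_4$ lie between $(1-\eta)^2\ell^2$ and $\ell^2$.

The function $\hat G/(2\pi)^2$ is an even probability density, rapidly decreasing on the scale $1/\ell$. Taylor's formula therefore gives $|\widehat{YG}-\hat Y|\le C\ell^{-2}(q^2+m^2)^{-3/2}$. On the other hand, $2\pi/|q|-\hat Y\ge\pi m^2/[|q|(q^2+m^2)]$. As $m\ell\to\infty$, we obtain uniformly in $q$
\begin{equation}
\hat W=(1+o(1))\Big(\frac{2\pi}{|q|}-\hat Y\Big)>0,\qquad \frac1{\hat W}\le C|q|\Big(1+\frac{q^2}{m^2}\Big). \label{What}
\end{equation}
Since $W(0)=m$, it follows that
\begin{equation}
\Big\langle\sum_{i<j}W(x_i-x_j)\Big\rangle\ge\cD_W(n)-\frac{Nm}2 . \label{ons}
\end{equation}
The error $gNm$ is negligible.

With $\chi_z=\chi(\cdot-z)$, the kinetic energy and the remaining interaction are averages over $z$:
\begin{equation}
p^2=\int\chi_zp^2\chi_z\frac{dz}{c_2}-\frac{\|\nabla\chi\|_2^2}{c_2},\qquad
(YG)(x-y)=\int\chi_z^2(x)Y(x-y)\chi_z^2(y)\frac{dz}{c_4}. \label{slide}
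\end{equation}
The gradient term costs $O(N/\ell^2)$, which is negligible.

\emph{Step 2: Hartree and exchange terms.} Fix $z$, and write $k=k(z)$ and $\rho=\bar\rho(z)$. Let $P_k$ project on $|p|\le k$. Its kernel $P_k(x)=kJ_1(k|x|)/(2\pi|x|)$ satisfies $P_k^2\le C|x|^{-3}$ and $\int P_k^2/r=4k\rho/3\pi$. Define
\[
\cW_z=\frac12\iint\chi_z^2(x)Y(x-y)\chi_z^2(y)\big\{\lambda+(n(x)-\rho)(n(y)-\rho)-|\Gamma-P_k|^2\big\}.
\]
Let $M=\chi^2(Y*\chi^2)/c_4$, so that $y_0:=\int M=\int YG\le2\pi/m$. Let $\Sigma_k=\widehat{YP_k}$. Expanding $\cW_z$ gives the identity
\begin{multline}
\frac12\iint\chi_z^2Y\chi_z^2\,n_2=\cW_z+c_4\rho\,(M*n)(z)-\frac{c_4y_0\rho^2}2\\
-\Tr\big(\chi_z^2\Sigma_k(p)\chi_z^2\Gamma\big)+c_4\int YGP_k^2 . \label{wick}
\end{multline}

The symbol $\Sigma_k$ is a convolution of two radially decreasing functions. It is therefore radially decreasing, and $0\le\Sigma_k\le k$. Let $\Sigma_*(z)$ be its value at $|p|=k$. Since $0\le\Gamma\le1$,
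\[
\Tr\big(\chi_z^2(\Sigma_k-\Sigma_*)\chi_z^2\Gamma\big)\le\Tr\big(\chi_z^2(\Sigma_k-\Sigma_*)P_k\chi_z^2\big)=2c_4\int YP_k^2-c_4\Sigma_*\rho .
\]
Also $1-G\le Cr^2/\ell^2\le e^{mr}-1$, which gives $Y(2-G)\le1/r$. The last two terms of (\ref{wick}) are therefore together at least
\begin{equation}
-c_4\Sigma_*(z)\big[(f_4*n)(z)-\rho\big]-c_4\frac{4k}{3\pi}\rho . \label{exch}
\end{equation}

\emph{Step 3: blending into a Fermi sea.} Put $g'=gc_2/c_4$ and
\[
\cE_z=\tfrac12\Tr\big(\chi_z(p^2-k^2)\chi_z\Gamma\big)+g'\cW_z .
\]
We claim that, with an absolute constant $C_0$,
\begin{equation}
\int\cE_z\frac{dz}{c_2}\ge-\frac\pi2\int\bar\rho^2+\big(\ec-C_0(\eps+\eta)\big)g^2N-o(g^2\Lambda^2). \label{local}
\end{equation}

Suppose first that $k\ge g^{1/3}$. Tile a torus of side $L=J\ell$ by $J^2$ squares. Let $\chi_i$ be the translate of $\chi_z$ to the $i$th square, and let $\tilde\chi=(1-\sum_i\chi_i^2)^{1/2}$. The map
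\[
f\mapsto\big((\chi_if)_i,\ \tilde\chi f\big)
\]
is an isometry from $L^2$ of the torus into a direct sum of $J^2$ copies of $L^2(\mathbb R^2)$ and one copy of $L^2$ of the torus.

On the $i$th summand place the correspondingly translated state of the dot, with data $\Gamma_i$ and $\lambda_i$. On the last summand place the Fermi sea $P$ of the torus, with Fermi momentum $k$. Restrict the product of these states along the isometry. Cumulants of independent states add, so the resulting state on the torus has
\[
\Gamma'=\sum_i\chi_i\Gamma_i\chi_i+\tilde\chi P\tilde\chi,\qquad
\lambda'(x,y)=\sum_i\chi_i^2(x)\chi_i^2(y)\lambda_i(x,y).
\]
Moreover,
\[
\Gamma'-P=\sum_i\chi_i(\Gamma_i-P)\chi_i-\Delta,
\]
where
\[
\Delta(x,y)=\tfrac12P(x-y)\Big[\sum_i|\chi_i(x)-\chi_i(y)|^2+|\tilde\chi(x)-\tilde\chi(y)|^2\Big].
\]
Thus $|\Delta(x,y)|\le C|P(x-y)|\,|x-y|^2/\ell^2$.

Let $J\to\infty$. The kernel of $P$ is bounded and converges locally uniformly to $P_k$, while $Y$ decays exponentially. The kinetic energy per square satisfies
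\[
J^{-2}\langle K\rangle\to\tfrac12\Tr\big(\chi_z(p^2-k^2)\chi_z\Gamma\big)+\frac\pi2c_2\rho^2+O(1),
\]
where the $O(1)$ comes from $\rho\int|\nabla\tilde\chi|^2$ over one square. By (\ref{Vexp}) and (\ref{HS}), up to terms that are $o(J^2)$,
\[
\langle\cV[Y]\rangle\le J^2\big[\cW_z+C(N+\ell^2)^2e^{-cm\ell}\big]+\|Y\Delta\|_{\rm HS}\langle\cN\rangle^{1/2}+\frac12\iint Y|\Delta|^2 .
\]
Here $Y\Delta$ is the product of kernels. The exponential term bounds the interaction between different squares. By (\ref{range}) it is smaller than any power of $g$.

From $P_k^2\le Cr^{-3}$ we get, for large $J$,
\[
\|Y\Delta\|_{\rm HS}^2\le\frac{CL^2}{m\ell^4},\qquad \iint Y|\Delta|^2\le\frac{CL^2}{m^2\ell^4}.
\]
We also have $g\langle\cN\rangle\le\langle K\rangle+C_0g^2L^2$. By Young's inequality, $g'$ times the two $\Delta$ terms is at most $\eps\langle K\rangle+(C_0\eps+o(1))g^2L^2$.

Rescaling to Fermi momentum one turns the coupling into $g'/k\le2g^{2/3}$ and the screening into $m/k\le g'/k$. Proposition 2 therefore applies, uniformly in $z$. It yields
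\[
\cE_z\ge-\frac\pi2c_2\rho^2-|\ec|g'^2\rho\,\ell^2-(C_0\eps+o(1))g^2\ell^2 .
\]
Note that $g'^2\ell^2/c_2\le(1-\eta)^{-4}g^2$.

If $k<g^{1/3}$, use instead (\ref{wick}) with $n_2\ge0$, $\Sigma_k\ge0$ and $c_4M\le2\pi\chi^2/m$. This gives
\[
\cE_z\ge\Tr\Big(\chi_z\Big(\frac{p^2}2-\frac{Cgk^2}m\Big)\chi_z\Gamma\Big)-C\ell^2gk^3
\ge-C\ell^2\Big(\frac{g^2k^4}{m^2}+gk^3\Big).
\]
The bound vanishes outside the dot. The ring $0<k<g^{1/3}$ has area $\pi g^{4/3}\Lambda^2$, so it contributes $O(g^{5/2}\Lambda^2)$ to (\ref{local}). This proves (\ref{local}).

For a Slater determinant $\lambda=0$, and hence $\lambda'=0$. The second part of Proposition 2 then gives (\ref{local}) without $\ec$.

\emph{Step 4: the electrostatic remainder.} Combining (\ref{ons})--(\ref{local}), we find
\[
\langle H'\rangle\ge F(n)+\big(\ec-C_0(\eps+\eta)\big)g^2N-o(g^2\Lambda^2),
\]
where
\begin{multline*}
F(n)=\int\big[V_{\rm c}+\pi f_2*\bar\rho+gM*\bar\rho-gf_4*\Sigma_*\big]n+g\cD_W(n)\\
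-\frac{\pi+gy_0}2\int\bar\rho^2+g\int\Sigma_*\bar\rho-g\int\frac{4k}{3\pi}\bar\rho .
\end{multline*}

We first evaluate $F(\bar\rho)$. Each of $f_2$, $M/y_0$ and $YG/y_0$ is an even probability density with support of diameter $O(\ell)$. For any such density $f$,
\[
\Big|\int\bar\rho\,(f*\bar\rho)-\int\bar\rho^2\Big|\le C\ell^{3/2}\|\bar\rho\|_{(3/4)}^2\le C\ell^{3/2}\Lambda^{1/2}.
\]
Also $\|f_4*\bar\rho-\bar\rho\|_1\le C\ell\Lambda$. Writing $\cD_W=\cD-\cD_{YG}$, the three terms of size $gy_0\int\bar\rho^2$ cancel. We obtain
\[
F(\bar\rho)=E_0+O\big(gm^{-1}\ell^{3/2}\Lambda^{1/2}+g\ell\Lambda\big),
\]
and the error is negligible by (\ref{range}).

For $\nu=n-\bar\rho$, which has zero integral,
\begin{gather*}
F(n)-F(\bar\rho)=g\cD_W(\nu)+\int\zeta n+\int(u_1+u_2+u_3)\nu,\\
u_1=\pi f_2*\bar\rho,\qquad u_2=g(M-YG)*\bar\rho,\qquad u_3=-gf_4*\Sigma_* .
\end{gather*}
Take $U$ as in Lemma 1, with value $U_0$ near the disc, and put $U_\Lambda=U(\cdot/\Lambda)$. Since $g\Lambda\to\infty$, eventually $\zeta\ge U_\Lambda-U_0$ everywhere. Hence $\int\zeta n\ge\int U_\Lambda\nu$. Minimizing over $\nu$ gives
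\[
F(n)-F(\bar\rho)\ge-Q(U_\Lambda+u_1+u_2+u_3),\qquad Q(u)=\frac1{2g(2\pi)^2}\int\frac{|\hat u|^2}{\hat W}.
\]

We estimate the pieces using (\ref{What}). The function $(1+q^2/m^2)|\hat f_2|^2$ is uniformly bounded. After the substitution $q\to q/\Lambda$, dominated convergence gives
\[
Q(U_\Lambda+u_1)=\frac{\Lambda}{4\pi g}\Big(\Big\|\frac{\rho_0}2+U\Big\|^2_{(1/2)}+o(1)\Big).
\]
Next, $M$ and $YG$ are even with equal integrals, and $\|\nabla M\|_1\le C/(m\ell)$. Therefore
\[
|\hat M-\widehat{YG}|\le\frac Cm\min\Big(\ell^2q^2,\frac1{1+|q|/m}\Big).
\]
It follows that $Q(u_2)\le Cgm^{-2}\ell^{1/2}\|\bar\rho\|^2_{(3/4)}$. Finally, $Q(u_3)\le Cg\ell^{-1}\|\Sigma_*\|_2^2\le Cg\Lambda^2/\ell$. Both are negligible. The cross terms are negligible by the Cauchy--Schwarz inequality, because $\Lambda/g=O(g^2\Lambda^2)$.

Let $N\to\infty$, then let $\eps,\eta\to0$, and optimize over $U$ with Lemma 1. $\square$

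\subsection{The upper bound for the dot}

We use Lieb's theorem \cite{Lieb} in the following form. Let $0\le\Gamma\le1$ and $\Tr\Gamma=N$. Then there is a mixed $N$-electron state with one-body density matrix $\Gamma$ whose two-body density matrix is at most $(\Gamma\otimes\Gamma)(1-{\rm Ex})$, where ${\rm Ex}$ exchanges the two electrons. For a nonnegative pair interaction, its energy is thus at most the Hartree--Fock functional of $\Gamma$. The same bound holds for the energy of some Slater determinant.

\medskip\noindent\textbf{Proposition 4.} \emph{We have}
\begin{align*}
E_{\rm HF}/k_0^2&\le E_0-c_*\Lambda/g+o(g^2\Lambda^2),\\
E/k_0^2&\le E_0-c_*\Lambda/g+\ec g^2N+o(g^2\Lambda^2).
\end{align*}

\noindent\emph{Proof. Step 1: the uncorrelated state.} Take $\sigma$ as in Lemma 1 and put
\[
\rho=\bar\rho+(g\Lambda)^{-1}\sigma(\cdot/\Lambda),\qquad \tilde k=\sqrt{2\pi\rho}.
\]
For large $N$, $\rho$ is nonnegative. Let $\omega=\ell^{-1}\omega_1(\cdot/\ell)$, with $\ell=g^{-11/10}$ as before. Here $\omega_1$ is a real radial Schwartz function with $\|\omega_1\|_2=1$ and with $\hat\omega_1$ supported in the unit disc. Define
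\[
\Gamma_0=\int\omega_zP_{\tilde k(z)}\omega_z\,dz .
\]
Then $0\le\Gamma_0\le1$, and its density $n_0=\rho*\omega^2$ has mass $N$. Let $\Phi$ be the state supplied by Lieb's theorem.

The kinetic energy of $\Gamma_0$ is
\[
\frac\pi2\int\rho^2+O(N/\ell^2)=\frac\pi2\int\bar\rho^2+\frac\Lambda{2g}\int\rho_0\sigma+o(g^2\Lambda^2).
\]

For the electrostatic energy we use (\ref{class}). Let $d$ be the distance to the edge of the dot. Outside the dot, $\zeta\le Cgd(1+d/\Lambda)$. Inside it, $\rho\le C(d/\Lambda)^{1/2}$. Hence $\int\zeta n_0\le Cg\ell^{5/2}\Lambda^{1/2}$. Similarly,
\[
g\cD(\bar\rho*\omega^2-\bar\rho)\le Cg\ell^{5/2}\|\bar\rho\|_{(3/4)}^2 .
\]
Both are negligible. Convolution with $\omega^2$ does not increase $\cD$, so $g\cD(n_0-\bar\rho)\le(\Lambda/g)\cD(\sigma)+o(g^2\Lambda^2)$.

The exchange integral of $\Gamma_0$ equals
\[
X=\iint dz\,dz'\int\frac{dq}{(2\pi)^2}\,|\widehat{\omega_z\omega_{z'}}(q)|^2\,F_{\tilde k(z),\tilde k(z')}(q),
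\]
where $F_{k,k'}$ is the Fourier transform of $P_kP_{k'}/r$. This function is a multiple of the convolution of $1/|q|$ with the indicators of two discs. It is therefore nonnegative and increasing in $k$ and $k'$. By scaling and Lipschitz continuity, $F_{k,k}(q)\ge2k^3/(3\pi^2)-Ck^2|q|$.

Replace both radii by the smaller one and use $\|\nabla\tilde k^3\|_1\le C\Lambda$. This gives
\[
X\ge\int\frac{4\tilde k}{3\pi}\rho-C\ell\Lambda-\frac{C\Lambda^2}\ell=\int\frac{4k}{3\pi}\bar\rho-o(g\Lambda^2).
\]
Consequently
\begin{equation}
\langle H'\rangle_\Phi\le E_0+\frac\Lambda g\Big[\cD(\sigma)+\frac12\int\rho_0\sigma\Big]+o(g^2\Lambda^2). \label{HFup}
\end{equation}
The same bound holds for some Slater determinant. With Lemma 1, this proves the first claim.

\emph{Step 2: adding correlations.} Fix small $\delta,\eta>0$. Let $\vartheta$ be a smooth radial function of compact support, with $0\le\vartheta\le1$, that vanishes for $\big||p|-1\big|\le\delta$.

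Choose a fixed finite family of disjoint squares in the open unit disc that carries a fraction at least $1-\eta$ of $\int\rho_0$. Dilate it by $\Lambda$ to obtain squares $Q_j$, and let $k_j$ be the value of $k$ at the centre of $Q_j$. Take the squares so fine that $|\tilde k/k_j-1|<\delta/4$ on the doubled squares for large $N$.

For $|p|,|p'|>k_j>|h|,|h'|$, set
\[
t_j(p,p',h,h')=-\frac{2\pi}{|p-h|}\,
\frac{\vartheta(p/k_j)\vartheta(p'/k_j)\vartheta(h/k_j)\vartheta(h'/k_j)}{\frac12(p^2+p'^2-h^2-h'^2)},
\]
and set $t_j=0$ otherwise. This function is smooth and has compact support. With spin indices $s,s'$, define
\[
A_j^+=\frac12\sum_{s,s'}\int_{Q_j}dx\int\frac{dp\,dp'\,dh\,dh'}{(2\pi)^8}\,t_j\,e^{-i(p+p'-h-h')x}\,
\hat\psi_s(p)^*\hat\psi_{s'}(p')^*\hat\psi_{s'}(h')\hat\psi_s(h).
\]
Let $A=g\sum_j(A_j^+-A_j^{+*})$. It conserves the electron number, and our trial state is $e^A\Phi e^{-A}$. We need two facts.

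(i) Call an operator \emph{local} if it is built from even monomials in fields smeared with fixed Schwartz functions centred at points $x+y_i$. The monomials are integrated over $x$ in a region of area $O(\Lambda^2)$, and over the $y_i$ with a weight whose moments are uniformly bounded at each order. A local operator has norm $O(\Lambda^2)$.

The operator $A/g$ is local. Even monomials with distant centres commute up to rapidly decreasing terms. Hence the commutator of a local operator with $A/g$ or with the kinetic energy $H_0$ is local.

The same holds for the commutator with a pair interaction $v$ that is integrable and rapidly decreasing. Indeed, all our states contain only momenta below a fixed bound, so the fields in $v$ may be smeared as well. Commutators between operators belonging to different squares have norm $O(\Lambda)$.

(ii) The operator $A_j^{+*}$ is a superposition of products of four fields $c$. These are smeared particle and hole annihilators whose momenta satisfy $\big||p|/k_j-1\big|\ge\delta/2$. If such a field is centred within $\Lambda^{1/2}$ of $Q_j$, then $\langle c^*c\rangle_\Phi=O(\Lambda^{-\infty})$.

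To see this, insert the definition of $\Gamma_0$, or $1-\Gamma_0=\int\omega_z(1-P_{\tilde k(z)})\omega_z\,dz$ for holes. Points $z$ in the doubled square contribute zero, because the Fourier supports are disjoint. Other points contribute only tails of $\omega$. Fields centred farther from $Q_j$ carry a weight $O(\Lambda^{-\infty})$. Thus, up to $O(\Lambda^{-\infty})$, the state $\Phi$ acts as a vacuum for these fields.

\emph{Step 3: the change in energy.} For a fixed small $\kappa>0$, split $1/r=v+w$ with
\[
w(x-y)=\frac2{\sqrt\pi}\int_0^\kappa e^{-t^2|x-y|^2}dt=\int f(x)f(y)\,d\mu(f).
\]
Here $f(x)=e^{-2t^2|x-z|^2}$ and $d\mu=8\pi^{-3/2}t^2\,dt\,dz$ for $0<t<\kappa$. Put $\hat n(f)=\sum_if(x_i)$. Up to a constant,
\[
H'=H_0+g\sum_{i<j}v(x_i-x_j)+\sum_i\Xi(x_i)+g\mathcal F,
\]
where
\[
\Xi=V_{\rm c}+g\,w*n_0,\qquad \mathcal F=\frac12\int\Big(\hat n(f)-\int fn_0\Big)^2d\mu(f).
\]
We treat these terms in turn.

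Since each monomial of $A$ conserves the number, in its commutator with $\sum_i\Xi(x_i)$ we may subtract from $\Xi$ its value at the centre of the monomial. We have $|\nabla\Xi|\le Cg(\ln\Lambda+|x|/\Lambda)$. The first commutator has expectation $O(\Lambda^{-\infty})$ by (ii). The second has norm $O(g^3\Lambda^2\ln\Lambda)$ by (i). The change of this term is therefore negligible.

For $\mathcal F$, Lieb's theorem gives $\langle\mathcal F\rangle_\Phi\le Nw(0)/2\le C\kappa\Lambda^2$. The same subtraction as for $\Xi$ gives
\[
\|[A,\hat n(f)]\|\le Cgt\int_{|x|\le\Lambda}(1+t|x-z|)^{-3}dx .
\]
By Young's inequality, $\int\|[A,\hat n(f)]\|^2d\mu\le C\kappa g^2\Lambda^2$. The triangle inequality then shows that $\langle\mathcal F\rangle^{1/2}$ grows by at most $C\kappa^{1/2}g\Lambda$. Hence $g\langle\mathcal F\rangle$ grows by at most $C\kappa g^2\Lambda^2$, with $C$ independent of $\kappa$.

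Finally, expand the conjugated $H_0$ to second order in $A$, and the conjugated $gv$ to first order. By (i), both remainders have norm $O(g^3\Lambda^2)$. In the retained terms, move each $c$ to the right and each $c^*$ to the left. By (ii), only the terms with all four fields contracted survive, and the first-order term of $H_0$ drops out.

These full contractions are the same as in the uniform gas, up to boundary terms $O(g^2\Lambda)$. Use the notation of Proposition 2 for Fermi momentum $k_j$. Let $v_I$ and $u_I$ be the pair amplitudes of $v$ and of $1/r$, and let $\vartheta_I$ be the product of the four cutoffs. The amplitude of $A_j^+$ is $-\vartheta_Iu_I/\xi_I$. The square $Q_j$ thus contributes
\begin{equation}
g^2|Q_j|\lim_{L\to\infty}\frac1{L^2}\sum_I\frac{\vartheta_I^2|u_I|^2-2\vartheta_I\operatorname{Re}\bar v_Iu_I}{\xi_I}+o(g^2\Lambda^2). \label{gain}
\end{equation}

As $\kappa\to0$, $\hat v\to2\pi/|q|$ uniformly on the momentum transfers that occur. The numerator in (\ref{gain}) becomes $-(2\vartheta_I-\vartheta_I^2)|u_I|^2$. As $\vartheta\uparrow1$, the limit in (\ref{gain}) tends to $\ec k_j^2/2\pi$, by (\ref{ec}) and scaling. The sum $\sum_j|Q_j|k_j^2/2\pi$ is a Riemann sum for $\int\bar\rho=N$.

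Let $N\to\infty$, then $\kappa\to0$, and then $\vartheta\uparrow1$ and $\eta\to0$. The energy (\ref{HFup}) is lowered by $(|\ec|-o(1))g^2N$. Optimizing over $\sigma$ proves the second claim. $\square$

\section{Results and Discussion}

\noindent\textbf{Theorem.} \emph{Fix $\gamma_0,\tau>0$. As $N\to\infty$ through all integers, the expansion (\ref{main}) holds uniformly for $\gamma_0\le\gamma\le N^{1/8-\tau}$. The Hartree--Fock energy has the same expansion without the term $\ec\gamma^2N$. In particular,}
\[
\frac{E(N,\gamma)-E_{\rm HF}(N,\gamma)}{\gamma^2N}\longrightarrow\ln2-1+\beta(2)-\frac8{\pi^2}\beta(4).
\]

\noindent\emph{Proof.} Propositions 3 and 4 match along every admissible sequence $(N,\gamma)$. Multiply them by $k_0^2=3N/R^2$. The three terms of (\ref{E0}) become the first three terms of (\ref{main}). Furthermore $k_0^2g^2=\gamma^2$ and $k_0^2\Lambda/g=12N/(\pi\gamma^2)$, which gives the other two. $\square$

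\medskip
Table \ref{tab} lists the terms by their dependence on $N$ and $\gamma$. The range of couplings includes every fixed $\gamma>0$. It extends almost to $\gamma\sim N^{1/8}$, where $g$ becomes of order one and the dot ceases to be a dense gas.

\begin{table}[h]
\caption{Terms of the ground-state energy of model (\ref{H}), with $\alpha=(3\pi/4)^{1/3}$.\label{tab}}
\begin{tabular}{l|c|c}
\hline
origin & coefficient & dependence\\ \hline
electrostatics & $3\alpha^2/5$ & $\gamma^{2/3}N^{5/3}$\\
kinetic energy & $9/(16\alpha^2)$ & $\gamma^{-2/3}N^{4/3}$\\
exchange & $-8\sqrt3/(7\pi\alpha)$ & $\gamma^{2/3}N^{7/6}$\\
relaxation of the density & $-1/12-1/(4\pi^2)$ & $\gamma^{-2}N$\\
correlation & $-0.192496\ldots$ & $\gamma^2N$\\ \hline
\end{tabular}
\end{table}

At fixed $\gamma$, the limit theorem of \cite{LSY} yields the first line of the table, with relative error $o(1)$. The present theorem adds the other four lines and has relative error $o(N^{-2/3})$. It also shows that shell oscillations are $o(N)$, and that the best Slater determinant misses the true energy by a definite amount per electron.

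The value of $\ec$ is due to \cite{RK,LG}. Kunz and Rueedi \cite{KR} predicted a correlation energy proportional to $N$, and found that its direct part is independent of the confinement. Their formal expansion uses the mean-field scaling $\gamma\sim N^{-1/4}$, which lies outside our range. Our result proves the corresponding statement at fixed confinement, where the dot is much larger than the screening length. The theorem of \cite{CMZ} concerns the homogeneous gas in three dimensions, where the ring diagrams have to be summed, and is not used here.

The estimates of \cite{LBDL} are restricted to closed shells with at most twenty electrons. Their exactness is based on the invariance of the potential under an exchange of the $x$-coordinates of two electrons alone. The Coulomb repulsion does not have this invariance for $N\ge3$. For example, the positions $(0,0),(1,1),(2,2)$ give $\sum_{i<j}1/r_{ij}=5/(2\sqrt2)$. Exchanging the first two $x$-coordinates gives $1/\sqrt2+2/\sqrt5$. That argument therefore does not establish the tabulated energies as exact. The bounds above use no such symmetry and no assumption on nodal surfaces.

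The theorem is asymptotic. Its proof removes several cutoffs by dominated convergence and gives no rate for the remainder. It therefore provides no error bar at a given small $N$, and it does not replace numerical work on few-electron dots.

\section{Conclusions}

We have obtained the ground-state energy of $N$ Coulomb-interacting electrons in a planar harmonic confinement through order $N$, with every coefficient in closed form. The result holds for any fixed positive coupling and for any filling of the shells. It identifies the correlation energy of a large dot as $\ec\gamma^2N$.

The lower bound rests on an operator inequality for the uniform gas, which is transferred to the dot without a surface error. The upper bound rests on a local unitary rotation of a semiclassical state. A quantitative remainder, and the extension to couplings $\gamma\to0$ and to the dilute regime $\gamma\gtrsim N^{1/8}$, are not treated here.

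\begin{thebibliography}{99}
\bibitem{RM} S. M. Reimann and M. Manninen, Rev. Mod. Phys. \textbf{74}, 1283 (2002).
\bibitem{LBDL} F. Luczak, F. Brosens, J. T. Devreese and L. F. Lemmens, \emph{Many Body Diffusion and Interacting Electrons in a Harmonic Confinement}, arXiv preprint (February 2000).
\bibitem{GPP} A. Gonzalez, B. Partoens and F. M. Peeters, Phys. Rev. B \textbf{56}, 15740 (1997).
\bibitem{PL} M. Pedersen Lohne, G. Hagen, M. Hjorth-Jensen, S. Kvaal and F. Pederiva, Phys. Rev. B \textbf{84}, 115302 (2011).
\bibitem{LSY} E. H. Lieb, J. P. Solovej and J. Yngvason, Phys. Rev. B \textbf{51}, 10646 (1995); J. Yngvason, arXiv:math-ph/9812009.
\bibitem{OHK} Yu. N. Ovchinnikov, A. Halder and V. V. Kresin, \emph{Flat Thomas-Fermi artificial atoms}, arXiv:1312.0689.
\bibitem{KR} H. Kunz and R. Rueedi, \emph{Atoms and quantum dots with a large number of electrons: the ground state energy}, arXiv:0912.4463.
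\bibitem{Odr} A. Odriazola et al., \emph{Scaling in the correlation energies of two-dimensional artificial atoms}, arXiv:1209.1408.
\bibitem{MF} C. Hainzl, M. Porta and F. Rexze, arXiv:1806.11411; N. Benedikter, P. T. Nam, M. Porta, B. Schlein and R. Seiringer, arXiv:2005.08933; M. R. Christiansen, C. Hainzl and P. T. Nam, arXiv:2405.01386.
\bibitem{CL} G. Casadei and S. Lill, \emph{The ground state energy of a mean-field Fermi gas in two dimensions}, arXiv:2601.00750.
\bibitem{CMZ} Y. Chen, Y. Ma and Z. Zhao, \emph{The Gell-Mann--Brueckner formula through constant order for Coulomb jellium in the thermodynamic limit}, arXiv:2612.34140.
\bibitem{RK} A. K. Rajagopal and J. C. Kimball, Phys. Rev. B \textbf{15}, 2819 (1977); A. Isihara and L. Ioriatti, Phys. Rev. B \textbf{22}, 214 (1980).
\bibitem{LG} P.-F. Loos and P. M. W. Gill, \emph{Exact energy of the spin-polarized two-dimensional electron gas at high density}, arXiv:1103.2379, Eqs.~(16) and (21).
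\bibitem{CLY} J. G. Conlon, E. H. Lieb and H.-T. Yau, Commun. Math. Phys. \textbf{116}, 417 (1988).
\bibitem{Lew} M. Lewin, J. Funct. Anal. \textbf{260}, 3535 (2011).
\bibitem{LLS} M. Lewin, E. H. Lieb and R. Seiringer, \emph{The local density approximation in density functional theory}, arXiv:1903.04046.
\bibitem{Has} M. B. Hastings, \emph{Perturbation theory and the sum of squares}, arXiv:2205.12325.
\bibitem{GHNS} E. L. Giacomelli, C. Hainzl, P. T. Nam and R. Seiringer, \emph{The Huang-Yang conjecture for the low-density Fermi gas}, arXiv:2505.22340.
\bibitem{Lieb} E. H. Lieb, Phys. Rev. Lett. \textbf{46}, 457 (1981).
\bibitem{Wolfe} P. Wolfe, J. Math. Phys. \textbf{12}, 1215 (1971).
\bibitem{GHL} D. Gontier, C. Hainzl and M. Lewin, Phys. Rev. A \textbf{99}, 052501 (2019).
\end{thebibliography}
\end{document}
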